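\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\ep{\epsilon}
\def\th{\vartheta}
\def\vol{\operatorname{Vol}}
\def\im{\operatorname{Im}}
\def\re{\operatorname{Re}}

\title{Dark Regions in Polyhedral Rooms in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A room with curved mirror walls may contain an open region that no ray from a given point source ever enters. In the known examples with flat walls the dark set has measure zero. We show that in every sufficiently high dimension there is a polyhedral room in which a point source leaves an open region dark, and that this region may fill all but an arbitrarily small fraction of the room. We also obtain a polyhedral obstacle with connected exterior that traps every ray from a point source.
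\end{abstract}

\section{Introduction}

By a {\it polyhedral room} in $\R^d$ we mean a finite union $\Omega$ of compact $d$-dimensional convex polytopes such that the interior of $\Omega$ is connected. A {\it ray} in $\Omega$ moves with unit speed, is reflected by the usual law at the facets of $\partial\Omega$, and is absorbed if it meets a face of lower dimension. For an interior point $p$ let $I(p)$ be the union of all rays issued from $p$. A {\it dark region} is a non-empty open subset of $\Omega$ disjoint from $I(p)$.

The illumination problem, attributed to Straus and popularized by Klee \cite{K}, asks how much of a mirrored room a single source can fail to light. If curved walls are allowed, dark regions exist, as L. and R. Penrose \cite{PP} showed using the foci of an ellipse (see also \cite{C}). Curved mirrors can also trap large families of rays \cite{OM}. Flat mirrors do not focus, and it is a long-standing question whether they can produce a dark region at all.

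What is known points towards a negative answer. Tokarsky \cite{T} found polygons with a dark point, and prisms over them are polyhedra with a dark segment; recent examples are in \cite{WT}. Leli\`evre, Monteil and Weiss \cite{LMW} proved that in a rational polygon every source has only finitely many dark points, and Wolecki \cite{W} that there are only finitely many dark pairs. For the related question of trapping, O'Rourke and Petrovici \cite{OP} conjectured that finitely many disjoint segments in the plane cannot retain all the light of a point source, although they can retain individual non-periodic rays \cite{MSZ}. To our knowledge no polyhedral room with a dark set of positive measure was known in any dimension.

In high dimensions the answer turns out to be positive.

\begin{theorem}\label{main}
There is $d_0$ such that for every $d\ge d_0$ and every $\ep>0$ there exist a polyhedral room $\Omega\subset\R^d$ and an interior point $p$ of $\Omega$ with
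$$\vol\big(\overline{I(p)}\big)<\ep\,\vol(\Omega).$$
In particular, $\Omega$ has a dark region.
\end{theorem}

\begin{corollary}\label{trap}
For every $d\ge d_0$ there exist a compact polyhedron in $\R^d$ with connected complement, and a point of this complement, such that all rays issued from that point stay in a bounded set.
\end{corollary}

The value of $d_0$ given by the proof is enormous, and our method says nothing about $d=2$ or $d=3$. Our mirrors meet along edges, so the conjecture of \cite{OP} is not affected.

The mirrors form a reversible computer through which the light circulates. The beam spreads, and the computer repeatedly measures the spreading and corrects it. The results of the measurements cannot simply be discarded, since two different rays never merge. They are written instead into the position of the virtual source of the beam, in some spare coordinates. This is possible because rays from one point form a spherical front, whose centre can be recovered by watching a ray at two different times. Computing with reflections goes back to \cite{FT} and \cite{RTY}. We also use Bennett's method of undoing a computation \cite{B1}, his analysis of Maxwell's demon \cite{B2}, and the idea of zooming measurements from quantized control \cite{BL}. Our task is to make one finite system of flat mirrors work for ever, and for all directions at once.

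To describe the computer, let $V=\R^{1+K}$, with coordinates $(x_0,x)=(x_0,x_1,\dots,x_K)$ and basis $e_0,\dots,e_K$, and let $Q=[0,1/2]^{J+1}$, with coordinates $y_0,\dots,y_J$. Write $\|\cdot\|$ for the distance to the nearest integer. For a ray in $V\times Q$ we have $y_j=\|\psi_j\|$, where the {\it phase} $\psi_j\in\R/\Z$ advances with a constant velocity $v_j>0$. The $V$-component of the velocity is denoted by $u$. Set $\beta=\sqrt5-2$.

\begin{definition}\label{scheme}
A {\it scheme} consists of a number $\Lambda>0$ and a finite directed graph with an initial vertex. A {\it run} is a motion of a particle in $V\times Q$, divided into {\it ticks}. A tick begins at a vertex, with the particle on the hyperplane $x_0=0$. Each vertex is of one of four kinds.

(a) A {\it motion} applies a given isometry $\Phi$ of $V$ to the position and velocity.

(b) A {\it push} of $\psi_j$ requires $\psi_j\in(0.11,0.14)$, and adds $\beta$ to $\psi_j$.

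(c) A {\it split} has two outgoing edges. One is selected by the sign of a given affine function $f(x_2,\dots,x_K,y)$, evaluated where the ray crosses the hyperplane $x_0=x_1$.

(d) A {\it merge} has two incoming edges, marked $+$ and $-$. It requires the sign of such a function $f$ to agree with the mark of the edge just used.

Otherwise a vertex has at most one incoming and one outgoing edge; the initial vertex is a trivial motion with no incoming edge. After the operation the particle moves freely until $x_0=\Lambda$. Then $\Lambda$ is subtracted from $x_0$, and the next tick begins at the next vertex. The vector $\th=\Lambda(u_1,\dots,u_K)/u_0$ is called the {\it drift}. A run {\it fails} if a requirement is violated, if a needed edge is missing, or if $|x_i|>10$ or $|\th_i|>1$ for some $i\geq 1$ at the beginning of a tick. Absorption, at an edge of $Q$ or where $f=0$, is not a failure.
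\end{definition}

Theorem \ref{main} will be deduced from the next statement.

\begin{theorem}\label{run}
There exist a scheme to which Proposition \ref{mirrors} below applies, a point $o$ with $x_0(o)=0$ and all $y_j(o)=1/4$, a unit vector $v$, a number $\rho>0$ and integers $N_0\ge4$, $B\ge62$ with the following property. Put $N_{n+1}=N_n^B$. Let $|P-o|<\rho$, and assume that
\begin{equation}\label{rat}
\begin{array}{c}
\mbox{for all $j$ and $n$, $y_j(P)$ is within $N_n^{-60}$ of a rational}\\
\mbox{number in $[0,1]$ with denominator at most $N_n$.}
\end{array}
\end{equation}
Then for every ray issued from $P$ in a direction within $\rho$ of $v$, the run that starts where the line of this ray crosses $x_0=0$ never fails.
\end{theorem}

Sect. 2 derives Theorem \ref{main} from Theorem \ref{run} and sets up the basic subroutines. Theorem \ref{run} is proved in Sect. 3, apart from one step which occupies Sect. 4. The mirrors are constructed in the Appendix.

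\section{Preliminaries}

Suppose that each motion vertex of a graph is assigned a {\it model}, that is, an orthogonal map of $V$ fixing $e_0$. We say that $\Phi$ is {\it $\delta$-close} to its model if its linear part is within $\delta$ of the model and $|\Phi(0)|\le20$.

\begin{proposition}\label{mirrors}
Let $K\ge2$. For every graph with models there is $\delta>0$ such that the following holds whenever $\Lambda>1/\delta$ and all motions are $\delta$-close to their models, whatever the functions $f$. There are finitely many disjoint convex polytopes in $V\times Q$ such that, for every run which does not fail and has all $v_j\le10^{-3}|u|/\Lambda$, the ray with the same initial data in the complement of these polytopes stays in a fixed bounded set. The ball of radius $1/10$ about the starting point of such a run misses the polytopes, and the ray does not return to it.
\end{proposition}

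The proof is in the Appendix. The next proposition collects all the light of a source into one narrow beam.

\begin{proposition}\label{horn}
Given $o$, $v$ and a small $\rho>0$ as in Theorem \ref{run}, there are a polyhedral cup within $\rho$ of $o$ and a finite set ${\cal F}\subset\Q$ with the following property. For every small $\eta>0$ there is a point $p$ in the cup such that each ray from $p$ which is not absorbed leaves the cup for good, in a direction within $\rho$ of $v$, as if issued from a point $P$ with $|P-o|<\rho$ and all $y_j(P)\in1/4+\eta{\cal F}$.
\end{proposition}

\begin{proof}
Take a very narrow convex polyhedral cone about $v$, with apex $o$ and rational facet normals. Cut it off by a hyperplane $x_0=\mbox{const}$ near $o$ and thicken its walls outwards. Let $p=o+\eta p_0$, with $p_0$ a rational vector pointing into the cone. By Sinai's theorem \cite{S} (see also \cite{BFK}), the number of reflections of a ray in a convex polyhedral cone is bounded by a constant depending only on the cone. Hence each surviving ray leaves through the mouth, as if issued from $o+\eta Op_0$, where $O$ is one of finitely many rational orthogonal matrices. For small $\eta$ its direction is close to that of the segment from $o$ to the exit point, and so to $v$.
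\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{trap}]
Apply Proposition \ref{horn} with $\eta=N_m^{-61}$ and $m$ large. For $n\le m$ each $y_j(P)$ is within $N_n^{-60}$ of $1/4$. For $n>m$ it is itself rational, with denominator at most $N_m^{62}\le N_n$. Thus (\ref{rat}) holds. By Theorem \ref{run} and Proposition \ref{mirrors}, all rays from $p$ stay in a bounded subset of $V\times Q$.

Take a large cube $V_0\subset V$, and let $\Omega$ be the closure of the complement of the polytopes and the cup in $V_0\times Q$. Its interior is connected, since the polytopes are convex and disjoint and $\dim V\ge2$. The lit part does not depend on $V_0$, so the theorem follows for $d_0=K+J+2$. For $d>d_0$ multiply $\Omega$ by a cube. For the corollary, remove the interior of $\Omega$ from a larger cube and cut a tunnel from the outside to a dark part of $\partial\Omega$.
\end{proof}

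We now describe schemes as programs. Finitely many {\it bits} of memory are obtained by taking one copy of the graph for each state of the bits. A permutation of these states merely reattaches edges, and takes no time. A split {\it sets} a bit, previously $0$, to the truth value $[f>0]$. A merge {\it erases} a bit which is known to equal $[f>0]$. An instruction may be made conditional on bits which it does not change. When the condition fails we execute an idle tick, so that conditions do not affect durations.

If the sign of $f$ is certain not to change for a few ticks, then $[f>0]$ can be added mod $2$ to any bit: set an auxiliary bit, add it, erase it. Similarly we can apply a bijective piecewise translation with polygonal pieces, provided the particle is safely away from the cuts. We set bits naming the piece, translate, and erase the bits by testing the image piece.

The program works in stages, each with a large parameter $N$. Constants $C$ and $O(\cdot)$ may depend on the scheme but not on $N$. Each coordinate $x_r$ has a {\it nominal value}, and its actual value differs from this by an {\it error} $\xi_r$. The coordinate $x_1$ has nominal value $0$. The {\it gauge} $x_2$ has nominal value $\omega=N^{-B-1}$. Four coordinates form complex numbers $Z$ and $W$, nominally $0$ between subroutines. All other coordinates are {\it counters}: a counter holding the integer $n$ has as nominal value the representative of $n\beta$ mod $1$ in $(-1/2,1/2)$.

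\medskip
\noindent{\bf Standing Assumption.} Between subroutines all errors and drifts are at most $N^{-B-2}$ in absolute value. Counters hold integers of absolute value at most $N^B$.
\medskip

This will be verified in Sect. 3. We have
\begin{equation}\label{dio}
\|n\beta\|\ge\frac1{10|n|}\quad,\quad n\ne0,
\end{equation}
and the points $m\beta$, $0\le m<M$, are $O(1/M)$-dense mod $1$. Adding $\pm1$ to a counter is a piecewise translation, and by (\ref{dio}) its cuts are safely avoided. Two counters $x_r$, $x_s$ hold the same integer exactly when $|x_r-x_s|<x_2$, again with a safe margin. A counter is compared with a constant in the same way.

A {\it loop} with index $i$ and bound $n\ge1$ uses a bit $b$. It is entered with $i=0$ and $b=1$. One pass adds $[i=0]$ to $b$, executes the body, increases $i$, and adds $[i=n]$ to $b$. The loop is left when $b=1$. All passes have the same duration, and a reversed loop returns $i$ to $0$.

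Put $U=N^{60}$. A {\it bounded formula} is built from polynomial inequalities with integer coefficients, Boolean operations, and quantifiers over the integers in $[0,U)$. Its {\it complexity} is the maximum of the number of free variables, the nesting depth of the quantifiers and the degrees. The parameter $N$ is allowed as a free variable.

\begin{proposition}\label{arith}
Let $F$ be an injective partial map acting on some counters, with values in $[0,U)$, and on some bits. Assume that for each pair of states of the bits its graph is given by a bounded formula of complexity at most $c$, and that $N$ and $U$ are held in counters. Then a subroutine, independent of $N$, performs $F$ in place. It uses at most $c'$ auxiliary counters, which hold $0$ before and after. Its duration depends only on $N$. For large $N$ the duration and all counter values are at most $N^{c'}$. Here $c'$ depends only on $c$.
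\end{proposition}

\begin{proof}
All loops will have bound $U$. In such a loop the condition $i<z$ is held by a bit which is raised at the start and lowered when $i=z$. Nested loops can therefore add the value of a polynomial to a counter. Its sign is found by running another counter through $0,1,\dots,U^{c+1}$ and noting whether equality occurs. Boolean operations are performed on bits, and a quantifier is evaluated by counting witnesses in a loop. After each answer has been copied, the computation is undone, as in \cite{B1}. To perform $F$ on $z$, loop over all candidates for $F(z)$ and add the right one to fresh counters and bits. In the same way subtract $F^{-1}$ of the result from $z$. Finally interchange the old and new counters and bits. The depth of the loops is bounded in terms of $c$.
\end{proof}

The relation $y=2^x$ is given by a bounded formula (see \cite[Ch. V]{HP}). So are inequalities in $\Q(\sqrt5)$, integer parts, and the choice of the least integer with a bounded property. We use this freely.

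The next proposition produces arbitrarily small corrections from a fixed finite set of isometries. Let $R$ denote rotation by an angle $\gamma$ close to $1/10$. The model of such a motion is the rotation by $1/10$.

\begin{proposition}\label{small}
Suppose $N\gamma\equiv\alpha\pmod{2\pi}$ with $|\alpha|\le N^{-B-1}$. There are two subroutines, of duration $O(N)$, whose graphs and models do not depend on $\gamma$, $\Lambda$ or $N$.

(a) A {\rm shift} translates $\im Z$ by $2\sin\alpha$. Apart from this it changes the errors by $O(N|\th|)$, and it preserves the drift.

(b) A {\rm kick} adds $\kappa\alpha$ to the drift of $\im Z$, where $\kappa>0$ depends only on $\Lambda$. Apart from this it changes the drift by $O(\alpha^2+|\alpha||\th|)$ and the errors by $O(N|\alpha|+N|\th|)$.

Conjugating by $Z\mapsto\overline Z$ reverses the signs of both corrections.
\end{proposition}

\begin{proof}
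(a) Apply to $Z$ the maps $R^{-N}$, $Z\mapsto Z+1$, $R^N$, and then $R^N$, $Z\mapsto Z-1$, $R^{-N}$. The composition is the translation by $e^{i\alpha}-e^{-i\alpha}$.

(b) We tilt the beam, turn it $N$ times about $e_0$, and undo these operations with the opposite tilt. The difficulty is to keep $Z$ bounded meanwhile.

Let $S=[0,1]^2$. A rotation by $\gamma$ is a product of three shears with parameters less than $1$ in absolute value. Hence three successive cuts and translations give a bijective piecewise translation $\Pi:RS\to S$. For $Z\in S$ and $|W|=1/2$ define
$$\Theta(Z,W)=\big(\Pi R\{Z+W\},\,RW\big),$$
where $\{\cdot\}$ is reduction mod $\Z^2$ into $S$. This map is a bijection. We realize it by one pass of a loop, lasting a fixed number $c_1$ of ticks, assuming that $Z$ has nominal drift $W/c_1$ and $W$ has nominal drift $0$. After $t$ ticks of the pass, the quantity $\hat Z=Z+(1-t/c_1)W$ is nominally unaffected by the drift, and it can be tested because it is linear in the coordinates. Initially it is $Z+W$, and finally it is $Z$. Reduce $\hat Z$ mod $\Z^2$, setting bits by tests on $\hat Z$ and erasing them by tests on $\hat Z-W$. Then rotate $Z$ and $W$ together, which also rotates the drift, and apply $\Pi$ to $\hat Z$. If instead $Z$ has drift $-W/c_1$, the same steps in reverse order, with $\hat Z=Z+(t/c_1)W$, realize $\Theta^{-1}$.

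Let $W_0=1/2$. Every point tested along the $\Theta$-orbit of $(Z_0,W_0)$ is the image of $Z_0$ under a measure preserving piecewise isometry. Since $\sum k^{-2}<\infty$, there are an absolute constant $c>0$ and a point $Z_0\in S$ such that, for every $k$, the points tested in the $k$th pass are at distance at least $c/k^2$ from the cuts.

Define $\phi$ by $\tan\phi=W_0/(c_1\Lambda)$, and let $L_\phi$ be the rotation by $\phi$ in the plane of $x_0$ and $\re Z$. The kick consists of five steps. First, $L_\phi$ and a translation send the nominal ray to the ray with drift $W_0/c_1$ which is at $(Z_0,W_0)$ one tick later. Second, we make $N$ passes of $\Theta$. Third, we apply $L_{-2\phi}$ and a translation, chosen so that a ray with drift $W_0/c_1$ gets drift $-W_0/c_1$ and is at the same position one tick later. Fourth, we make $N$ passes of $\Theta^{-1}$. Fifth, $L_\phi$ and a translation send the ray at $(Z_0,W_0)$ with drift $-W_0/c_1$ to the nominal ray. The three tilts have the identity as model, as $\phi=O(1/\Lambda)$.

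After the second step $W=e^{i\alpha}W_0$, so the third step reverses the drift up to $O(\alpha)$. Throughout, the ray is within $O(|\xi|+N|\th|+N|\alpha|)=o(N^{-2})$ of the orbit of $(Z_0,W_0)$, traversed forwards and then backwards. Thus all tests have their nominal outcomes, and all rays considered undergo the same isometry. Its linear part is $L_\phi R^{-N}L_{-2\phi}R^NL_\phi=I+O(\alpha)$. This sends $e_0$ to $e_0+2\alpha\sin\phi\;e+O(\alpha^2)$, where $e$ is the unit vector of the axis $\im Z$. The nominal ray ends with error $O(N\alpha)$, and the flight has length $O(N)$. The estimates follow, with $\kappa=2\Lambda\sin\phi$.
\end{proof}

\section{Proof of Theorem \ref{run}}

Fix $\ell=2^{10000}$. The number $N_0$ will be a large power of $\ell^{100}$. Stage $n$ of the program has parameter $N=N_n$. It consists of $J$ {\it blocks}, followed by a short closing routine. A block consists of $11$ {\it periods}, and a period of $U$ {\it slots}. The slots are the passes of one loop, and all have the same duration $T=T(N)$. Put $D=UT$. A slot has the following parts.

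\begin{enumerate}
\item A {\it window} of a fixed number of ticks, containing all pushes and all tests involving $y$.
\item The number $U=N^{60}$ is built in a counter by nested loops.
\item The {\it corrections} described below are made: exchanges, a test of the sign of $\im Z$, and at most $N^3$ shifts or kicks.
\item The data are updated by an injective map, using Proposition \ref{arith}.
\item The counter holding $U$ is returned to $0$.
\end{enumerate}

Every operation that might be needed is present in every slot, and is replaced by idle ticks when it is not needed. The data include the numbers of the current period and slot. They also include an integer $g\ge0$, the {\it record}. To {\it record} a quantity $z\in\{0,\dots,m-1\}$ means to replace $g$ by $mg+z$ and $z$ by $0$.

The number of integer data and the complexity of the updates described here and in Sect. 4 are bounded by absolute constants. The numbers $B$, $K$, $J$ enter the updates only through coefficients and finite case distinctions. So there is an absolute constant $c_*$ such that, for large $N$, both $T$ and all counter values in a slot are at most $N^{c_*}$. Set
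$$B=c_*+62\quad,\quad A=2B+2 .$$
Then $D\le N^{B-2}$. Let $K$ be large enough to provide all the counters, including those needed to compute $N^B$ by nested loops, and set $J=KA(B-1)$. This determines the graph and the models. Next we fix $\delta$ from Proposition \ref{mirrors}, then a large $\Lambda$, and then $N_0$.

It remains to choose the angles $\gamma$. In a stage, shifts and kicks are used for finitely many purposes, and for each purpose a value $\alpha_n$ is prescribed in stage $n$. For each purpose and each residue class of $n$ mod $3$ we use a separate angle $\gamma$, such that
\begin{equation}\label{angle}
\mbox{$N_n\gamma$ is within $N_n^{-AB-10}$ of $\alpha_n$ mod $2\pi$, for all $n$ in the class.}
\end{equation}
Such a $\gamma$ is obtained from nested intervals, because $N_{n+3}=N_n^{B^3}$ and $B^3>AB+12$. It can be taken as close to $1/10$ as we wish if $N_0$ is large. Hence all motions are $\delta$-close to their models.

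Let $t$ be the time since emission from $P$. We prove by induction that the run reaches the beginning of stage $n$ without failure (unless absorbed), and that at this moment the following hold.

\begin{itemize}
\item[(i)] One counter holds $N$, one holds $N_{n-1}$ (or $0$ if $n=0$), the record satisfies $g<N$, and all other counters hold $0$.
\item[(ii)] $|\th_r|\le N^{-A}$ and $|\xi_r|\le N^{-A}D$ for all $r$.
\item[(iii)] $|t|\le N^2$, and $\psi_j=y_j(P)+G_j\beta+v_jt$ with integers $0\le G_j\le N$.
\end{itemize}

Let the $x$-coordinates of $o$ be the nominal values for $n=0$, with $g=0$. Let $v$ be proportional to the vector with $V$-component $\Lambda e_0$ and all $y$-components $1/\ell$. If $\rho$ is small, then (i)--(iii) hold for $n=0$. The speed $|u|$ is constant along a run, and we may also assume that the constants $s_j=\Lambda v_j/|u|$ satisfy
\begin{equation}\label{speed}
|s_j-1/\ell|\le\ell^{-10}.
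\end{equation}

Consider stage $n$. Its first update records $N_{n-1}$. The first two periods of each block reduce the error and drift of one coordinate, and the other nine dispose of the record. The blocks are grouped into $A(B-1)$ {\it cycles} of $K$ blocks, one block for each coordinate.

Suppose that at the beginning of a cycle
\begin{equation}\label{cold}
|\th_r|\le\ep\quad,\quad|\xi_r|\le\ep D\quad\mbox{for all }r,
\end{equation}
where $N^{-AB+1}\le\ep\le N^{-A}$. We show that (\ref{cold}) holds at its end with $\ep/N$ in place of $\ep$. Put $\eta=\ep D/N^2$. The cycle lasts $11KD$ ticks. During it all drifts will be $O(\ep)$ and all errors $O(\ep D)=O(N^{-B-4})$, which gives the Standing Assumption.

In the block for $x_r$ we first {\it exchange} the error and drift of $x_r$ with those of $\im Z$ (unless $x_r=\im Z$). To do this we give $\im Z$ the same nominal value as $x_r$, interchange the two coordinates by an isometry, and return $\im Z$ to the nominal value $0$. If $x_r$ is a counter, we use $\im Z$ as a counter and add and subtract the value in loops. If $x_r$ is the gauge, we use shifts by $\pm\omega$.

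Next we {\it centre} $\im Z$. Write $N^3=2^m$. For $i=m-1,\dots,0$, using one slot for each $i$, set a bit by the sign of $\im Z$, and apply $2^i$ shifts of size $\eta$ in the opposite direction. Initially $|\im Z|\le CN^2\eta\le2^m\eta$. The movement due to drift during these slots is $O(\ep T\log N)=o(\eta)$. So this bisection ends with $\im Z=O(\eta)$. The bits determine an integer $M$ with $|M|<N^3$ such that the initial value was $M\eta+O(\eta)$.

We centre $\im Z$ at the beginning of the first period, and again at the beginning of the second. If $\th$ is its drift, then just before the second centring $\im Z=\th D+O(\eta)$. The second integer $M$ therefore satisfies $\th=M\eta/D+O(\eta/D)$. Apply $|M|$ kicks, each changing the drift by $\eta/D$ in the direction opposite to the sign of $M$. Then repeat the exchange, and record the outcomes of both centrings. These have at most $N^6$ possible values.

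There are $O(N^3)$ shifts and kicks in the cycle, and the kicks have $\alpha=O(\ep/N^2)$. By Proposition \ref{small} and (\ref{angle}), their side effects and inaccuracies change errors by $o(\eta)$ and drifts by $o(\eta/D)$ in total. Thus from the end of its block to the end of the cycle, $x_r$ has drift $O(\eta/D)=O(\ep/N^2)$ and error $O(\eta)=O(\ep D/N^2)$. This proves the assertion about (\ref{cold}).

If $g<N^2$ before these two periods, then $g<N^8$ after them. The following is proved in Sect. 4.

\begin{proposition}\label{dispose}
The last nine periods of block $j$ ($1\le j\le J$) can be programmed, without shifts or kicks, so that the run does not fail in them and so that they take any record $g<N^8$ to a record $g<N$. They restore the other data and increase $G_j$ by at most $N^{41}$. No other $G_i$ is changed.
\end{proposition}

After all the cycles, (\ref{cold}) holds with $\ep=N^{-AB}=N_{n+1}^{-A}$. The closing routine computes $N^B$ in a counter, in $O(N^B)$ ticks. It interchanges the counters so that $N^B$ and $N$ occupy the places required by (i). It then installs the new gauge: it shifts $\im Z$ to $N_{n+1}^{-B-1}$, interchanges $\im Z$ with $x_2$, and shifts $\im Z$ back by $\omega$. The two shifts use the old value of $N$ as loop bound. At the end the errors are $O(N_{n+1}^{-A}N^B)$, so (ii) holds for stage $n+1$. The stage has lasted $O(N_{n+1})$ ticks, and $N+N^{41}\le N_{n+1}$, which gives (iii).

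The stages are the passes of an endless loop. Its entry bit is erased by the test $N=N_0$, and the residue of $n$ mod $3$ is kept in bits. This completes the induction. \qed

\section{On the disposal of the record}

This section proves Proposition \ref{dispose}. We measure the phases $\psi_0$ and $\psi_j$, write $g$ into $\psi_j$, erase $g$, and then erase the measurements. The phase $\psi_0$ is never pushed, and serves as a clock.

Number the ticks by $k$, with $k=0$ at the first window of the stage, and number the periods of the stage by $h=0,1,\dots$. Outside the kicks a tick takes time $(\Lambda/|u|)(1+O(|\th|^2))$. The stage contains $O(N^3)$ kicks, each of $O(N)$ ticks. Hence during the nine periods, and before the pushes, (iii) and (\ref{rat}) give
\begin{equation}\label{linear}
\psi_i=a_i+ks_i+O(N^{-60})\quad,\quad a_i=r_i+G_i\beta+\Delta s_i\quad,\quad i=0,j .
\end{equation}
Here $r_i\in[0,1]$ is rational with denominator at most $N$, we have $G_0=0$ and $G_j\le N$, and $\Delta=O(N^4)$ is a real number, the same for both phases. The program does not know $\Delta$. After the pushes the same formula holds with the new $G_j$.

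Consider one phase, and omit its index. Put $E=\ell^4$ and $q=N^{50}$. In slot $i$ of period $h$ the {\it reference tick} is
$$k_i=(hU+i)T+(i\bmod2)E .$$
It lies in the window, which we take of length $2E$. The numbers $\chi_i=a+k_is\in\R/\Z$ satisfy
$$\chi_{i+3}=\chi_{i+2}+\chi_{i+1}-\chi_i\quad,\quad\chi_i-2\chi_{i+1}+\chi_{i+2}=\pm2Es .$$
Group the slots of a period in threes. The triple of values $\chi_i$ of one group is taken to that of the next by a fixed matrix ${\cal M}\in GL_3(\Z)$. The absolute values of the entries in each row of ${\cal M}$ sum to at most $5$, and ${\cal M}^{-m}=O(m)$. Let $Y_h=(\chi_0,\chi_1,\chi_2)$. An {\it estimate with denominator $p$} of a triple is an element of $(p^{-1}\Z/\Z)^3$.

\begin{lemma}\label{observe}
(a) During period $h$ the program can acquire an estimate of $Y_h$ with denominator $q$ and error $O(q^{-1}\log N)$.

(b) During period $h$ the program can erase any such estimate.

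In each case the bound on the record is multiplied by at most $N^{1/8}$.
\end{lemma}

\begin{proof}
Suppose that we hold an estimate of the current triple, with denominator $p$ and error at most $10/p$, where $p$ is a power of $\ell$ and $\ell\le p<q$. Let $\chi$ be one of the three values and $m/p$ its estimate. We first show how to compare $\chi$ with up to $21\ell$ thresholds $\theta$, all within $11/p$ of $m/p$.

The second difference of the estimate, together with (\ref{speed}), gives a number $\hat s$ with $|\hat s-s|\le20/(pE)$. Allot $\ell$ consecutive ticks after the reference tick to each threshold. Among them choose the first offset $\nu$ for which $m/p+\nu/\ell$ is within $1/\ell$ of $1/4$ mod $1$. At that tick the phase is near $1/4$, so it is equal to $y$. Prepare in advance a counter $x_r$ whose nominal value is within $1/(10\ell p)$ of $\theta+\nu\hat s$ mod $1$; an integer less than $U$ suffices. Test the sign of $y-x_r$. Since $\nu\le21\ell^2$, we have $\nu|\hat s-s|\le1/(10\ell p)$. So the test gives the sign of $\chi-\theta$ whenever $|\chi-\theta|>1/(3\ell p)$. The counters and offsets used are functions of the estimate and the thresholds. They are written by the preceding update and removed by the following one.

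(a) In each slot of the first group, set $2\ell$ bits by testing $y>1/4$ at consecutive ticks from the reference tick on. They give an estimate with denominator $\ell$ and error at most $2/\ell$. Compute it and record the bits.

Given an estimate for one group with denominator $p$ and error at most $2/p$, apply ${\cal M}$. This gives an estimate for the next group with error at most $10/p$. For each of its components $m/p$, set bits by comparing with the thresholds $(\ell m+l)/(\ell p)$, $|l|\le10\ell$. At most one comparison is uncertain, so the bits are monotone in $l$. They are thus equivalent to a residue $m'$ with $|m'-\ell m|\le10\ell+1$ and $\|\chi-m'/(\ell p)\|\le2/(\ell p)$. The pair $(m',\,m\bmod32)$ determines $m$ and the bits. At the end of the group we pass to these pairs and record the three residues mod $32$.

So the denominator is multiplied by $\ell$ at the cost of $15$ recorded bits. When it reaches $q$, apply the appropriate power of ${\cal M}^{-1}$ to obtain an estimate of $Y_h$.

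(b) Divide the numerators by $N^{1/100}$ and record the remainders. The new estimate has error at most twice the reciprocal of its denominator.

Suppose that before some group we hold an estimate with denominator $\ell p$ and error at most $10/(\ell p)$, where $p\ge\ell$. Write each numerator as
$$\ell m+32z+z'\quad,\quad0\le z<\ell/32\quad,\quad0\le z'<32 .$$
The numbers $m/p$ form an estimate with error at most $2/p$. Replace $z$ by the bits $[l\le z]$, $1\le l<\ell/32$. Consider the thresholds
$$\theta_l=\frac{\ell m+32l-16+z'}{\ell p},$$
which do not depend on $z$. We have $\chi>\theta_l$ exactly when $l\le z$, and $|\chi-\theta_l|\ge6/(\ell p)$. Hence each bit equals the outcome of the corresponding comparison, and a merge erases it. At the end of the group record the three numbers $z'$ and apply ${\cal M}$. We now hold an estimate for the next group with denominator $p$ and error at most $10/p$. When the denominator reaches $\ell$, record what is left.

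In both cases there are at most $50\log_\ell N$ groups. The bound on the record is multiplied by at most $CN^{3/100}\,2^{750\log_\ell N}\le N^{1/8}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dispose}]
In the first four periods acquire estimates of two consecutive triples $Y_h,Y_{h+1}$ for $\psi_0$, and then of two consecutive triples for $\psi_j$. After this $g<N^9$. The triple $Y_h$ is an affine function of $h$, the first component of $Y_0$ is $a$, and $h\le11J$. So the first component of $(h+1)Y_h-hY_{h+1}$ and the second difference of $Y_h$ provide estimates $\hat a_0,\hat s_0,\hat a_j,\hat s_j$, all with error $O(q^{-1}\log N)$. Represent $\hat a_0$ in $[0,1)$, and let
$$\Sigma=\Big\{r+G\beta+(\hat a_0-r'+m)\,\hat s_j/\hat s_0\Big\}\subset\R/\Z .$$
Here $r$ and $r'$ run over the rationals in $[0,1]$ with denominator at most $N$, and $G$ and $m$ over the integers with $0\le G\le N$ and $|m|\le N^5$. This set has at most $N^{11}$ elements. Eliminating $\Delta$ from (\ref{linear}), we get
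\begin{equation}\label{near}
\mbox{dist}(\hat a_j,\Sigma)\le N^{-43}.
\end{equation}

There is an integer $\mu$, $1\le\mu\le N^{32}$, such that
\begin{equation}\label{sep}
\|z\mu\beta-(\sigma-\sigma')\|>N^{-42}\quad\mbox{for all }\sigma,\sigma'\in\Sigma\mbox{ and all integers }0<z<N^9 .
\end{equation}
Indeed, if two values $\mu\ne\mu'$ violated (\ref{sep}) for the same $z,\sigma,\sigma'$, then $\|z(\mu-\mu')\beta\|\le2N^{-42}$, contrary to (\ref{dio}). So each of the at most $N^{31}$ triples $(z,\sigma,\sigma')$ excludes at most one value. Take the least admissible $\mu$. It is a function of $\hat a_0,\hat s_0,\hat s_j$, given by a bounded formula.

In each of the first $g\mu\le N^{41}$ slots of the fifth period, push $\psi_j$ once. Our estimates and the recurrence for $\chi_i$ predict the phase in these slots, allowing for the pushes already made, with error $O(N^{41}q^{-1}\log N)=o(1)$. By (\ref{speed}) we can therefore choose a tick of the window at which $\psi_j\in(0.11,0.14)$, as a push requires.

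At the end of the period make the following update. Add to all six components of the estimates for $\psi_j$ the multiple of $1/q$ nearest to $g\mu\beta$, and replace $g$ by $0$. The estimates are then accurate for the pushed phase. The update adds the same multiple of $1/q$ to $\hat a_j$, and does not change $\hat a_0,\hat s_0,\hat s_j$. So it does not change $\Sigma$ or $\mu$.

This update is injective on the set of data satisfying (\ref{near}) and $g<N^9$. For if two such data, with records $g>g'$, had the same image, then for some $\sigma,\sigma'\in\Sigma$
$$\|(g-g')\mu\beta-(\sigma-\sigma')\|\le2N^{-43}+1/q<N^{-42},$$
which contradicts (\ref{sep}). Thus Proposition \ref{arith} performs it, and the record has been erased.

Finally, for each phase the relations
$$Y_{h+5}=5Y_{h+1}-4Y_h\quad,\quad Y_{h+6}=6Y_{h+1}-5Y_h$$
define a unimodular transformation. Apply it to the estimates, and erase them in the last four periods by Lemma \ref{observe}(b). The record is then less than $N$, and $G_j$ has increased by $g\mu\le N^{41}$.
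\end{proof}

\section{Appendix}

This section proves Proposition \ref{mirrors}. We first construct a skeleton in $V$ for $\Lambda=1$. For vertices other than motions take the identity as model. Each vertex $a$ is given a point $P_a$, with the initial vertex at $0$. Each edge from $a$ to $b$ is given a broken line of length $1$ from $P_a$ to $P_b$, with the appropriate mirror at each corner.

The broken lines leave and arrive in the direction $e_0$, with two exceptions. The $+$ edge of a split leaves in the direction $e_1$, after reflection in the hyperplane $x_0=x_1$ translated to $P_a$. A parallel mirror close by restores the direction $e_0$. Symmetrically, the $+$ edge of a merge is turned to the direction $e_1$ shortly before $P_b$, and turned back at $P_b$. We require that:

\begin{itemize}
\item[(1)] the product of the linear parts of the reflections along an edge is the model of its first vertex;
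\item[(2)] the normals of the mirrors along an edge, after unfolding, span $V$;
\item[(3)] the corners and the points $P_a$ are distinct, and lie on no segments other than those ending at them.
\end{itemize}

We assemble the broken lines from small planar pieces, each entered and left in the direction $e_0$, and join them by straight connectors. The two mirrors at the ends of a connector are parallel, so they contribute nothing to (1). For a unit vector $e\perp e_0$, a piece which turns three times through $120^\circ$ in the plane of $e_0$ and $e$ contributes the reflection $e\mapsto-e$. Such reflections generate all models, which gives (1). To obtain (2), begin with $K+1$ straight pieces in general position.

Place the centres of all pieces in general position near $0$, except for one on each edge, which is placed so as to make the length equal to $1$. Since $\dim V\ge3$, no connector then passes through another centre or is parallel to the plane of an adjacent piece. Thus (3) holds if the pieces are small enough. The exact length is restored by slightly moving the distant piece.

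Use coordinates centred at $P_a$ before an edge and at $P_b$ after it. In these coordinates the composition of the reflections along the edge is the model followed by the translation by $-e_0$. Moving a mirror with normal $n$ produces infinitesimal translations along $n$ and infinitesimal rotations in the planes containing $n$. By (2) these span the Lie algebra of the isometry group of $V$. Hence, by the implicit function theorem, every nearby isometry is obtained by slightly moving the mirrors of the connectors.

Now dilate by $\Lambda$. If $\delta$ is small and $\Lambda>1/\delta$, we can make the composition along each edge exactly $\Phi_a$ followed by the translation by $-\Lambda e_0$. Here $\Phi_a$ is the identity at a split or merge, and the translation by $\beta e_0$ at a push. Unfolding shows that one edge then reproduces one tick, including the time taken.

Cut each mirror down to a polyhedral plate of radius $r\Lambda$ about its corner, with $r$ small and fixed before $\delta$, and multiply it by $Q$. For small $\delta$ a run that does not fail stays within $r\Lambda/10$ of the skeleton. By (3) it meets exactly the intended plates. These plates do not affect the phases. At a split or merge keep only the part $f\ge0$ of the plate in the hyperplane $x_0=x_1$. Rays with $f>0$ are reflected there and rays with $f<0$ pass, as Definition \ref{scheme} requires.

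At a push of $\psi_j$ use the two plates
$$\{x_0=y_j,\ 0.1\le y_j\le0.15\}\quad,\quad\{x_0=y_j-\beta,\ 0.1+\beta\le y_j\le0.15+\beta\},$$
cut off in the directions $x_1,\dots,x_K$ as before. A ray with $\psi_j\in(0.11,0.14)$ and $v_j\le10^{-3}|u|/\Lambda$ meets the first and then the second. The two reflections compose to $(x_0,y_j)\mapsto(x_0-\beta,y_j+\beta)$. The change in $x_0$ is cancelled by $\Phi_a$, so the net effect is the push.

Each plate is used for reflection on one side only. Write it as the part of $V\times Q$ where $f_0=0$ and $f_1,\dots,f_m\ge0$, with affine functions $f_i$ and with $f_0>0$ on the unused side. Replace it by the convex polytope
$$\{0\le f_0\le\lambda\min(f_1,\dots,f_m)\}\cap(V\times Q).$$
The rays which pass close to a plate without being reflected do so at a split or merge. They cross its hyperplane uniformly transversally, at a point where some $f_i<0$. Near the crossing $f_i$ differs from its value there by at most $C|f_0|$. So for small $\lambda>0$ these rays miss the polytope, and the polytopes are disjoint.

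All the rays considered stay within distance $3\Lambda$ of $\{0\}\times Q$. There is no mirror at the initial vertex and no edge returns to it, which gives the last assertion of the proposition. \qed

\end{document}
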